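\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=0.85in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{assn}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\parskip \medskipamount

\title{Last passage percolation in a Pareto environment:\\ regularity of the limit shape and exact fluctuation exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Last passage percolation asks for the directed path of largest total weight in a random environment. We consider the model on $\Z^2$ with i.i.d.\ weights of tail index $\alpha>2$. We prove that the shape function is strictly concave when $2<\alpha<4$, and continuously differentiable when $2<\alpha<3$. In the latter range we determine, up to constants and in every direction, the size of the fluctuations of the passage time and of the geodesic. In a dense set of directions these are $t^{3/(2\alpha-1)}$ and $t^{(1+\alpha)/(2\alpha-1)}$, as predicted in the physics literature. The model is not exactly solvable, and these results assume nothing about the shape. The proofs balance large weights against the cost of reaching them, as in the parabolic Anderson model, and then use this balance to constrain the shape itself.
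\end{abstract}

\section{Introduction}

This paper concerns directed last passage percolation (LPP) on the square lattice with heavy-tailed weights. We write sites as $(t,y)\in\Z^2$, call $t$ the time, and allow the steps $(1,0)$ and $(1,1)$. In the coordinates $(t-y,y)$ this is the usual corner growth model. Given i.i.d.\ weights $(\omega_v:v\in\Z^2)$, the passage time is
\[
L(v,v')=\max_{\pi:v\to v'}\ \sum_{z\in\pi}\omega_z ,
\]
where a path is identified with the set of sites that it visits after leaving $v$. A maximising path is a \textit{geodesic}. To first order the model is described by the concave \textit{shape function}
\[
g(\theta)=\lim_{t\to\infty}t^{-1}L(0,x_t),\qquad x_t=(t,\lfloor\theta t\rfloor),\quad \theta\in[0,1].
\]

Two basic questions are whether $g$ is strictly concave and differentiable, and how much the passage time and the geodesic fluctuate. For exponential and geometric weights, $g$ and the order of the fluctuations are known through exact formulas \cite{Rost,Joh}. For other laws the regularity of $g$ is a long-standing problem, and it is often taken as a hypothesis \cite{ADH,GRS,NP}. A large atom at the extreme value of the weights produces a flat piece \cite{DL}, at whose ends the shape is differentiable \cite{AD}. Non-polygonal shapes in first passage percolation were constructed in \cite{DH}, and differentiability is known for models in continuous space with a shear symmetry \cite{BD}.

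Suppose now that $\Pb(\omega_0>u)$ is of order $u^{-\alpha}$. For $\alpha<2$ the passage time grows superlinearly and its scaling limit was found by Hambly and Martin \cite{HM}; see \cite{AL,BT} for polymers and \cite{GGN} for $\alpha=2$. For $2<\alpha<5$ the growth is linear, but the fluctuations should still be driven by the largest weights. The prediction \cite{Zhang,Krug,BBP,GLBR,DZ} is that the passage time fluctuates by $t^\chi$ and the geodesic by $t^\xi$, where
\begin{equation}\label{eqn:exponents}
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{1+\alpha}{2\alpha-1}.
\end{equation}
We know of no earlier proof of \eqref{eqn:exponents} for any $\alpha>2$, nor of strict concavity or differentiability of $g$ for such weights. We work throughout under the following assumption, which includes the Pareto law.

\begin{assn}\label{assn}
The weights are i.i.d.\ and non-negative, and there are $\alpha\in(2,4)$ and $K_0\ge1$ such that $K_0^{-1}u^{-\alpha}\le\Pb(\omega_0>u)\le K_0u^{-\alpha}$ for all $u\ge1$.
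\end{assn}

Our first result concerns the shape. We let $\kappa=-g''$, a non-negative Radon measure on $(0,1)$.

\begin{theorem}\label{thm:shape}
Let Assumption \ref{assn} hold.
\begin{enumerate}[(i)]
\item The function $g$ is strictly concave on $[0,1]$.
\item If $\alpha<3$, then $g$ is continuously differentiable on $(0,1)$, and $\kappa$ is locally a doubling measure.
\end{enumerate}
\end{theorem}

To describe the fluctuations we need two scales. For $\theta\in(0,1)$ and $0\le r\le\theta\wedge(1-\theta)$, set
\[
d_\theta(r)=2g(\theta)-g(\theta+r)-g(\theta-r)=\int(r-|s-\theta|)_+\,\kappa(ds),
\]
and for $w>0$ define
\begin{equation}\label{eqn:delta}
\delta_\theta(w)=\max\{r\le\theta\wedge(1-\theta):d_\theta(r)^2\le w^{2-\alpha}r\},\qquad
\epsilon_\theta(w)=\sqrt{w^{2-\alpha}\delta_\theta(w)}.
\end{equation}
We let $W_t$ be the unique solution of $W_t=t\,\epsilon_\theta(W_t)$, and put $H_t=t\,\delta_\theta(W_t)$. Then
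\begin{equation}\label{eqn:balance}
tH_t=W_t^\alpha .
\end{equation}
Thus $W_t$ is the order of the largest weight in a strip of length $t$ and width $H_t$. It is also the cost, as measured by $g$, of a detour to the side of that strip.

We extend $g$ homogeneously by $g(t,y)=tg(y/t)$. We let $D_t$ be the largest value of $|y-\theta s|$ over sites $(s,y)$ on geodesics from $0$ to $x_t$.

\begin{theorem}\label{thm:fluct}
Let Assumption \ref{assn} hold with $\alpha<3$, and let $\theta\in(0,1)$. There are $c,C,t_0\in(0,\infty)$ such that, for all $t\ge t_0$ and $R\ge1$,
\begin{gather}
\E|L(0,x_t)-g(x_t)|\le CW_t,\qquad \Pb\big(L(0,x_t)\ge g(x_t)+RW_t\big)\ge cR^{-\alpha},\label{eqn:main1}\\
\Pb(D_t\ge RH_t)\le C/R,\qquad \Pb(D_t\ge cH_t)\ge c.\label{eqn:main2}
\end{gather}
\end{theorem}

Since $\E L(0,x_t)\le g(x_t)$, \eqref{eqn:main1} gives $\E|L(0,x_t)-\E L(0,x_t)|\asymp W_t$. It also shows that $(L(0,x_t)-g(x_t))/W_t$ is tight and that all its limit points are non-degenerate. We call $\theta$ a \textit{quadratic direction} if $d_\theta(r)\asymp r^2$ as $r\downarrow0$.

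\begin{theorem}\label{thm:exponents}
Let Assumption \ref{assn} hold, and let $\chi,\xi$ be as in \eqref{eqn:exponents}.
\begin{enumerate}[(i)]
\item If $\alpha<7/2$ and $\theta$ is a quadratic direction, then \eqref{eqn:main1} and \eqref{eqn:main2} hold, with $W_t\asymp t^\chi$ and $H_t\asymp t^\xi$.
\item If $\alpha<3$, then quadratic directions are dense in $(0,1)$. Moreover, for Lebesgue-almost every $\theta$ there is $c>0$ such that $W_t\ge ct^\chi$ and $H_t\ge ct^\xi$ for $t\ge1$.
\end{enumerate}
\end{theorem}

\begin{rmk}
\begin{enumerate}
\item For $2<\alpha<3$, Theorem \ref{thm:shape} verifies the regularity hypotheses on $g$ that are used in the study of Busemann functions and infinite geodesics in \cite{GRS}.
\item We do not prove the whole prediction \eqref{eqn:exponents}. For $\alpha<3$ we obtain it in a dense set of directions, but we cannot decide whether a given direction, such as the diagonal, belongs to this set. For $3\le\alpha<7/2$ our result is conditional on the direction being quadratic. For $\alpha\ge7/2$ we have $\chi\le1/2$, which is beyond our concentration estimates. We obtain no limit law.
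\end{enumerate}
\end{rmk}

Our starting point is the treatment by Archer and Pein \cite{AP} of the parabolic Anderson model with Pareto potential on a critical Galton-Watson tree, which builds on \cite{KLMS}. There the relevant scales come from matching the largest potential in a ball with the cost of reaching it, and paths are controlled through their visits to the sparse set of sites of high potential. In particular, \cite{AP} shows that this can be done in an irregular geometry, using bounds on volumes and no scaling limit. Here the unknown function $g$ supplies the irregular geometry, and \eqref{eqn:balance} is the matching condition.

The new step is to read this balance backwards. Let $g_w$ be the shape function after the weights are truncated at level $w$, as defined in Section \ref{sec:shape}. For $\alpha<3$ we prove that
\begin{equation}\label{eqn:gain}
g(\theta)-g_w(\theta)\asymp\epsilon_\theta(w)\qquad\text{as }w\to\infty,
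\end{equation}
locally uniformly in $\theta$. So large weights contribute most where $g$ is flattest. On a flat piece of $g$, they would contribute more in the middle than at the ends. This is impossible because $g_w$ is concave. A quantitative version of the same argument gives the doubling property.

Several tools are adapted from elsewhere. Lemma \ref{lem:exp} is in the spirit of the concentration inequalities of Maurey \cite{Maurey} and Talagrand \cite{Tal}, and its logarithmic truncation is as in Catoni \cite{Catoni}. Lemma \ref{lem:coarse} follows Alexander's approach to subadditive approximation \cite{Alex}. It avoids the usual logarithmic loss by joining intervals to points further back and further ahead, as in \cite{BSS}. The choice of nested intervals in Section \ref{sec:reg} is a standard device for martingales with bounded increments.

Section \ref{sec:shape} collects facts about $g$ and the scales. Section \ref{sec:weights} counts the large weights on a geodesic and gives the upper bound in \eqref{eqn:gain}. Section \ref{sec:mean} estimates the mean passage time. Section \ref{sec:fluct} proves Theorem \ref{thm:fluct} and the lower bound in \eqref{eqn:gain}, and Section \ref{sec:reg} proves Theorems \ref{thm:shape} and \ref{thm:exponents}.

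\textbf{Notation.} Constants $c,C$, and the meaning of ``large'', are uniform over $\theta\in[\theta_*,1-\theta_*]$. They may depend on $\theta_*>0$, on the law of the weights, and on the constant $A$ of Definition \ref{def:regular}. We drop the subscript $\theta$ when it is fixed.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Notation & Definition\\
\hline
$f(x)$ & $\E L(0,x)$\\
$\tau_w(u)$ & $(u-u^2/w)_+$\\
$L_w,\ f_w,\ g_w$ & $L,\ f,\ g$ for the weights $\tau_w(\omega_v)$\\
$G_w$ & $g-g_w$\\
$\ell_w$ & the affine function of Lemma \ref{lem:line}\\
$\bar\epsilon_\theta(w)$ & the envelope of $\epsilon_\theta$ in Definition \ref{def:regular}\\
$N_w(\pi)$ & number of sites of $\pi$ with weight exceeding $w$\\
$\Delta_t$ & the deficit of the mean defined in \eqref{eqn:Delta}\\
\hline
\end{tabular}
\end{center}

\section{The shape function}\label{sec:shape}

\subsection{Basic properties}

We use the following results of Martin.

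\begin{prop}[\cite{Martin}]\label{prop:martin}
Suppose that the weights are i.i.d.\ and non-negative, with $I=\int_0^\infty\Pb(\omega_0>u)^{1/2}du<\infty$.
\begin{enumerate}[(i)]
\item The function $g$ is concave and continuous on $[0,1]$, and $\max_{0\le y\le t}|L(0,(t,y))-g(t,y)|=o(t)$ almost surely. Also $f(t,y_t)/t\to g(\theta)$ whenever $y_t/t\to\theta$.
\item There is an absolute constant $C$ such that $f(t,y)\le CIt$.
\end{enumerate}
\end{prop}

By superadditivity, $f\le g$. Since $g$ is bounded and concave,
\begin{equation}\label{eqn:lip}
|g(\theta')-g(\theta)|\le C|\theta'-\theta|\qquad\text{for all }\theta'\in[0,1].
\end{equation}
All of this applies equally to the truncated weights $\tau_w(\omega_v)$. Note that $\tau_w(u)$ is non-decreasing in $w$ and vanishes for $u\ge w$, and that
\begin{equation}\label{eqn:loss}
u-\tau_w(u)=\min(u^2/w,\,u)\le\int_0^u\frac{4s}{s+w}\,ds .
\end{equation}

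The next lemma is the usual path-crossing argument.

\begin{lem}\label{lem:concave}
The map $y\mapsto f_w(t,y)$ is concave on $\{0,\dots,t\}$.
\end{lem}
\begin{proof}
A path from $(0,0)$ to $(t,y+1)$ must meet a path from $(0,1)$ to $(t,y)$. Exchanging them after a meeting point gives paths from $(0,0)$ to $(t,y)$ and from $(0,1)$ to $(t,y+1)$ with the same total weight. Hence $f_w(t,y+1)+f_w(t,y-1)\le2f_w(t,y)$.
\end{proof}

\subsection{The scales}

The function $d_\theta$ is convex, with $0\le d_\theta(r)\le Cr$. So $d_\theta(r)^2/r$ is non-decreasing and tends to $0$ as $r\downarrow0$. It follows that $\delta(w)>0$ and $d_\theta(\delta(w))\le\epsilon(w)$, with equality unless $\delta(w)=\theta\wedge(1-\theta)$.

\begin{lem}\label{lem:scales}
\begin{enumerate}[(i)]
\item For $q\ge1$, we have $q^{2-\alpha}\le\delta(qw)/\delta(w)\le1$ and $q^{2-\alpha}\le\epsilon(qw)/\epsilon(w)\le q^{1-\alpha/2}$.
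\item If $w\le1$ then $\delta(w)\ge c$, and if $w\ge1$ then $\epsilon(w)\le C\delta(w)$.
\item For $t\ge s\ge1$, we have $(t/s)^{1/3}W_s\le W_t\le(t/s)W_s$ and $H_s\le H_t\le(t/s)H_s$. Also $H_t\ge cW_t$ and $W_1\ge c$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from $d_\theta(\lambda r)\le\lambda d_\theta(r)$, applied with $\lambda=q^{2-\alpha}$. The first claim of (ii) follows from $d_\theta(r)\le Cr$. For the second, either $\epsilon=d_\theta(\delta)\le C\delta$, or $\delta\ge\theta_*$ and $\epsilon\le1$.

By (i), $w/\epsilon(w)$ is continuous, and is multiplied by a factor in $[q^{\alpha/2},q^{\alpha-1}]$ when $w$ is multiplied by $q$. So $W_t$ is well-defined and $(t/s)^{1/(\alpha-1)}\le W_t/W_s\le(t/s)^{2/\alpha}$. With \eqref{eqn:balance} this gives the first two claims of (iii). Finally, $W_1^\alpha=\delta(W_1)\le1$, so $W_1\ge c$ by (ii), and then $H_t/W_t=\delta(W_t)/\epsilon(W_t)\ge c$.
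\end{proof}

We measure the cost of a detour against a line lying slightly above $g$.

\begin{lem}\label{lem:line}
Let $w>0$, $\delta=\delta_\theta(w)$ and $\epsilon=\epsilon_\theta(w)$. There is an affine function $\ell_w$ with $\ell_w(\theta)=g(\theta)+\epsilon$ such that
\begin{align}
(\ell_w-g)(\theta+r)&\ge\frac{\epsilon|r|}{2\delta}&&\text{if }\theta+r\in[0,1],\label{eqn:below}\\
(\ell_w-g)(\theta+r)&\le2\epsilon+d_\theta(|r|)&&\text{if }|r|\le\theta\wedge(1-\theta).\label{eqn:above}
\end{align}
If $w\ge1$, its slope is bounded by $C$. Moreover, $\epsilon_{\theta'}(w)\le3\epsilon$ for all $\theta'\in(0,1)$ with $|\theta'-\theta|\le\delta$.
\end{lem}
\begin{proof}
By symmetry assume $\theta\le1/2$. Choose $\sigma$ so that $\tilde g(r)=g(\theta+r)-g(\theta)-\sigma r$ satisfies $\tilde g(\delta)=-\epsilon/2$. Then $\tilde g(-\delta)=\epsilon/2-d_\theta(\delta)\ge-\epsilon/2$, with equality unless $\theta-\delta=0$. Since $\tilde g$ is concave and $\tilde g(0)=0$, we get
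\[
\tilde g(r)\le-\frac{\epsilon|r|}{2\delta}\quad\text{for }|r|>\delta,\qquad \tilde g(r)\le\frac{\epsilon|r|}{2\delta}\le\epsilon-\frac{\epsilon|r|}{2\delta}\quad\text{for }|r|\le\delta .
\]
So $\ell_w(\theta+r)=g(\theta)+\sigma r+\epsilon$ satisfies \eqref{eqn:below}. The values of $\ell_w-g$ at $\theta\pm r$ are non-negative and sum to $2\epsilon+d_\theta(|r|)$, which gives \eqref{eqn:above}. The bound on $\sigma$ follows from \eqref{eqn:lip} and Lemma \ref{lem:scales}(ii).

If $|\theta'-\theta|\le\delta$, then \eqref{eqn:below} and \eqref{eqn:above} give $d_{\theta'}(q\delta)\ge q\epsilon-6\epsilon$. For $q\delta=\delta_{\theta'}(w)$ the left side is at most $\sqrt q\,\epsilon$. Hence $q\le9$, and $\epsilon_{\theta'}(w)=\sqrt q\,\epsilon\le3\epsilon$.
\end{proof}

We extend $\ell_w$ to a linear function by $\ell_w(s,y)=s\ell_w(y/s)$. For $\ell=\ell_{W_t}$, the lemma gives
\begin{align}
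(\ell-g)(s,y)&\ge\frac{W_t}{2H_t}|y-\theta s|&&\text{if }0\le y\le s,\label{eqn:cost}\\
(\ell-g)(s,y)&\le3W_s&&\text{if }1\le s\le t\text{ and }|y-\theta s|\le H_s.\label{eqn:cheap}
\end{align}

Fix $\gamma<1$ that exceeds each of the numbers $\alpha/2-1$, $(2\alpha-4)/3$, $\alpha-2$ which is less than $1$.

\begin{defn}\label{def:regular}
Let $\bar\epsilon_\theta(w)=\sup_{0<s\le1}s^\gamma\epsilon_\theta(sw)$. We call $\theta$ \emph{regular}, with constant $A$, if $\bar\epsilon_\theta\le A\epsilon_\theta$.
\end{defn}

The function $w^\gamma\bar\epsilon(w)$ is non-decreasing, and $w^{\alpha/2-1}\bar\epsilon(w)$ is non-increasing by Lemma \ref{lem:scales}(i). Splitting the integral at $u=w$, we obtain a constant $C_0=C_0(\alpha,\gamma)$ such that
\begin{equation}\label{eqn:hardy}
\int_0^\infty\frac{\bar\epsilon(u)}{u+w}\,du\le C_0\,\bar\epsilon(w),\qquad
\int_0^\infty\frac{u^{1-\alpha/2}}{u+w}\,du\le C_0\,w^{1-\alpha/2}.
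\end{equation}

\begin{lem}\label{lem:regular}
A direction $\theta\in(0,1)$ is regular in each of the following cases.
\begin{enumerate}[(i)]
\item $\alpha<3$. Here one can take $A=1$.
\item $\alpha<7/2$ and $\theta$ is quadratic. Here $W_t\asymp t^\chi$ and $H_t\asymp t^\xi$.
\item $g$ is affine near $\theta$. Here $\epsilon_\theta(w)\asymp w^{1-\alpha/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices that $w^\gamma\epsilon(w)$ be comparable to a non-decreasing function. In case (i) it is non-decreasing, by Lemma \ref{lem:scales}(i). In case (iii), $\delta(w)\asymp1$. In case (ii), $\epsilon(w)\asymp w^{1-\alpha/2}$ for $w\le1$, while for $w\ge1$ we have $\delta(w)\asymp w^{(2-\alpha)/3}$ and so $\epsilon(w)\asymp w^{-(2\alpha-4)/3}$. Thus $t\asymp W_t^{(2\alpha-1)/3}$, and \eqref{eqn:balance} gives $H_t\asymp t^{\alpha\chi-1}=t^\xi$.
\end{proof}

\section{Weight estimates}\label{sec:weights}

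\subsection{An exponential moment bound}

Let $\Pi$ be a non-empty finite family of finite sets of sites, let $c_\pi\in\R$ for $\pi\in\Pi$, and put $\Phi(a)=\max_{\pi\in\Pi}(c_\pi+\sum_{v\in\pi}a_v)$. Functions of a weight field are applied site by site.

\begin{lem}\label{lem:exp}
For every $w>0$,
\[
\E e^{\Phi(\tau_w(\omega))/w}\le e^{\E\Phi(\omega)/w}\qquad\text{and}\qquad
\E e^{\Phi(\tau_{w/2}(\omega))/w}\le e^{\E\Phi(\tau_w(\omega))/w}.
\]
In particular, $\E e^{L_w(0,x)/w}\le e^{g(x)/w}$.
\end{lem}
\begin{proof}
By scaling take $w=1$, and let $\phi(u)=\log(1+u)$. Since $\phi(u)\ge u-u^2/2$, we have $\tau_1\le\phi$ and $\tau_{1/2}\le\phi\circ\tau_1$. So it suffices to show that $\E e^{\Phi(\phi(a))}\le e^{\E\Phi(a)}$ for independent, non-negative, integrable $a_1,\dots,a_n$. Set
\[
\Phi_i=\E\big[\Phi(\phi(a_1),\dots,\phi(a_i),a_{i+1},\dots,a_n)\,\big|\,a_1,\dots,a_i\big].
\]
As a function of its $i$th argument $u\ge0$, $\Phi$ equals its value at $u=0$ plus $(u-U)_+$, where $U\in[0,\infty]$ depends on the other arguments. Condition on $a_1,\dots,a_{i-1}$, and let $k(u)$ be the mean of $(u-U)_+$ over $a_{i+1},\dots,a_n$. Then, for some constant $b$,
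\[
\Phi_{i-1}=b+\E k(a_i),\qquad \Phi_i=b+k(\phi(a_i)).
\]
The function $\phi$ is increasing and $1$-Lipschitz with $\phi(0)=0$, so $(\phi(u)-U)_+\le\phi((u-U)_+)$. Jensen's inequality gives $k(\phi(u))\le\log(1+k(u))$. Therefore
\[
\E[e^{\Phi_i}\mid a_1,\dots,a_{i-1}]\le e^b(1+\E k(a_i))\le e^{\Phi_{i-1}},
\]
and the claim follows by iterating.
\end{proof}

\subsection{Sites of high weight}

We now decompose a path at its visits to sites of weight exceeding $w$.

\begin{lem}\label{lem:visits}
For each $a\ge1$ there is $K<\infty$ such that, for all $w\ge1$ and $x=(t,y)$ with $0\le y\le t$,
\[
\E\max_{\pi:0\to x}\Big\{\sum_{v\in\pi}\tau_w(\omega_v)+awN_w(\pi)\Big\}\le\ell_w(x)+K\epsilon(w)t+w\log2 .
\]
\end{lem}
\begin{proof}
Write $Y$ for the maximum, and set $n=w/\epsilon(w)$ and $H=n\delta(w)$. Then $nH=w^\alpha$, and $H\ge c$ by Lemma \ref{lem:scales}(ii).

Let $v_1,\dots,v_k$ be the sites of a path with weight exceeding $w$, in order, and put $v_0=0$, $v_{k+1}=x$. The truncated weights vanish at $v_1,\dots,v_k$. So the truncated weight of the path is at most the sum of the truncated passage times between consecutive $v_j$, with the weights at $v_1,\dots,v_k$ omitted. For a fixed sequence $(v_j)$, these passage times and the events $\{\omega_{v_j}>w\}$ are independent. Summing over sequences and using Lemma \ref{lem:exp},
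\[
\E e^{Y/w}\le\sum_{k\ge0}(e^aK_0w^{-\alpha})^k\sum_{v_1,\dots,v_k}\ \prod_{j=1}^{k+1}e^{g(v_j-v_{j-1})/w}.
\]
Multiply by $\exp\{-(\ell_w(x)+K\epsilon(w)t)/w\}$ and distribute this factor over the increments. By \eqref{eqn:below}, an increment $(s,z)$ then contributes at most $\exp\{-Ks/n-|z-\theta s|/(2H)\}$. We bound the last increment by $1$. Each of the others has total contribution at most
\[
\sum_{s\ge1}\sum_{z\in\Z}\exp\Big\{-\frac{Ks}{n}-\frac{|z-\theta s|}{2H}\Big\}\le\frac nK(2+4H)\le\frac{Cw^\alpha}{K}.
\]
For $K=2Ce^aK_0$ the series in $k$ is at most $2$. Jensen's inequality completes the proof.
\end{proof}

\begin{prop}\label{prop:upper}
For all $w>0$, we have $G_w(\theta)\le C\bar\epsilon_\theta(w)$.
\end{prop}
\begin{proof}
Let $\pi_t$ be a geodesic for $L(0,x_t)$, and set
\[
\nu_t(u)=t^{-1}u\,\E N_u(\pi_t),\qquad \nu(u)=\limsup_{t\to\infty}\nu_t(u).
\]
Proposition \ref{prop:martin}(ii), applied to the indicators of $\{\omega_v>u\}$, gives $\nu_t(u)\le Cu^{1-\alpha/2}$ for all $u>0$. By \eqref{eqn:loss} and Fatou's lemma,
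\begin{equation}\label{eqn:lossrate}
\limsup_{t\to\infty}\frac1t\,\E\sum_{v\in\pi_t}\big(\omega_v-\tau_w(\omega_v)\big)\le4\int_0^\infty\frac{\nu(u)}{u+w}\,du .
\end{equation}
Insert $\pi_t$ into Lemma \ref{lem:visits}, divide by $t$, and use $t^{-1}(\ell_w(x_t)-f(x_t))\to\epsilon(w)$. This gives
\begin{equation}\label{eqn:closed}
a\nu(w)\le(K+1)\epsilon(w)+4\int_0^\infty\frac{\nu(u)}{u+w}\,du\qquad\text{for }w\ge1.
\end{equation}
For $w\le1$ we have $\nu(w)\le Cw^{1-\alpha/2}\le C'\epsilon(w)$ by Lemma \ref{lem:scales}(ii).

Take $a=8C_0\vee1$. For $\eta>0$, the quantity $S=\sup_{u>0}\nu(u)/(\bar\epsilon(u)+\eta u^{1-\alpha/2})$ is finite. By \eqref{eqn:hardy} and \eqref{eqn:closed},
\[
S\le\max\{C',\ (K+1)/a+S/2\}.
\]
So $S$ is bounded independently of $\eta$, and letting $\eta\downarrow0$ gives $\nu\le C\bar\epsilon$. The left side of \eqref{eqn:lossrate} is at least $G_w(\theta)$, so the result follows from \eqref{eqn:hardy}.
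\end{proof}

\section{The mean passage time}\label{sec:mean}

For integers $t\ge1$ define
\begin{equation}\label{eqn:Delta}
\Delta_t=\max\{g(t,y)-f_{W_t}(t,y):y\in\Z,\ |y-\theta t|\le H_t/2\},
\end{equation}
with $\max\emptyset=0$. The following lemma will be used twice, with different choices of $k$ and $w$.

\begin{lem}\label{lem:coarse}
Let $k\le t/100$ be a positive integer with $H_k\ge2$, and let $W_k\le w\le W_t$. Put $m=t-2k$, $y_k=\lfloor\theta k\rfloor$ and $\ell=\ell_{W_t}$. Let $h$ be the linear interpolation on $[0,t]$ of $y\mapsto\ell(t,y)-f_w(t,y)$. Then, for all $\theta'\in(0,1)$,
\[
\Big(1-\frac{w}{2W_t}\Big)h(m\theta'+2y_k)\le m(\ell-g_{w/2})(\theta')+w\log(Ct/k)+2\Delta_k+6W_k .
\]
\end{lem}
\begin{proof}
Set $b=\lfloor H_k/2\rfloor$ and $B=2\Delta_k+6W_k$.

\textbf{Step 1: one block.} For $j\in\Z$ and $u>0$, let $M_u(j)$ be the maximum of $L_u(p,q)-\ell(q-p)$ over sites
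\[
p\in\{0\}\times[0,b),\qquad q\in\{m\}\times[jb,(j+1)b)
\]
that are joined by a path. We only consider $j$ for which there is such a pair. Choose a pair $(p,q)$ attaining $M_w(j)$, as a function of the weights at times in $(0,m]$, and set $p'=(-k,-y_k)$ and $q'=(m+k,jb+y_k)$.

Each of $p-p'$ and $q'-q$ has the form $z=(k,y)$ with $|y-\theta k|\le H_k/2$. By \eqref{eqn:cheap}, such a vector satisfies
\[
f_w(z)\ge f_{W_k}(z)\ge\ell(z)-3W_k-\Delta_k .
\]
The weights at times outside $(0,m]$ are independent of $(p,q)$. Concatenating paths from $p'$ to $p$ to $q$ to $q'$ therefore gives
\begin{equation}\label{eqn:block}
\E M_w(j)\le B-h(jb+2y_k).
\end{equation}

\textbf{Step 2: many blocks.} Let $X_N=(Nm,Y_N)$, where $Y_N$ is a multiple of $b$ and $Y_N/N\to m\theta'$. Given a path from $0$ to $X_N$, record the interval $[J_ib,(J_i+1)b)$ that it occupies at time $im$. The increments $j_i=J_i-J_{i-1}$ satisfy $\sum_{i=1}^Nj_ib=Y_N$. Hence $L_{w/2}(0,X_N)-\ell(X_N)$ is at most the maximum, over such sequences, of a sum of independent copies of $M_{w/2}(j_1),\dots,M_{w/2}(j_N)$. By Jensen's inequality, Lemma \ref{lem:exp} and \eqref{eqn:block},
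\begin{equation}\label{eqn:skeleton}
\exp\Big\{\frac{f_{w/2}(X_N)-\ell(X_N)}{w}\Big\}\le e^{NB/w}\sum_{(j_i)}\exp\Big\{-\frac1w\sum_{i=1}^Nh(j_ib+2y_k)\Big\}.
\end{equation}
Let $\beta=w/(2W_t)$. The function $h$ is convex by Lemma \ref{lem:concave}, so
\[
\sum_ih(j_ib+2y_k)\ge(1-\beta)N\,h(Y_N/N+2y_k)+\beta\sum_ih(j_ib+2y_k).
\]
Since $f_w\le g$, \eqref{eqn:cost} and Lemma \ref{lem:scales}(iii) give
\[
\sum_je^{-\beta h(jb+2y_k)/w}\le\sum_{j\in\Z}e^{-|jb+2y_k-\theta t|/(4H_t)}\le\frac{CH_t}{b}\le\frac{Ct}{k}.
\]
Substitute these two bounds into \eqref{eqn:skeleton}, take logarithms, multiply by $w/N$ and let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:mean}
Suppose that $\theta$ is regular. Then $\Delta_t\le CW_t$ for all $t\ge1$. Moreover, if $x=(t,y)$ with $0\le y\le t$ and $|y-\theta t|\le3$, then
\begin{equation}\label{eqn:L1}
\E|L(0,x)-g(x)|\le CW_t .
\end{equation}
\end{prop}
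\begin{proof}
Both claims are immediate for bounded $t$, since $W_t\ge c$. Let $t$ be large and $|y-\theta t|\le H_t/2$. We apply Lemma \ref{lem:coarse} with $k=\lfloor t/512\rfloor$, $w=W_t$ and $\theta'=(y-2y_k)/m$. Then
\[
|\theta'-\theta|\le(H_t/2+2)/m\le\tfrac34\delta_\theta(w),
\]
so $\theta'\in[\theta_*/4,1-\theta_*/4]$. By \eqref{eqn:above}, $(\ell-g)(\theta')\le3\epsilon_\theta(w)$. Since $\delta_\theta$ is non-increasing, Lemma \ref{lem:line} gives $\epsilon_{\theta'}(u)\le3\epsilon_\theta(u)$ for all $u\le w$. So, by Proposition \ref{prop:upper} and regularity,
\[
G_{w/2}(\theta')\le C\bar\epsilon_{\theta'}(w/2)\le C\bar\epsilon_\theta(w)\le C\epsilon_\theta(w).
\]
As $t\epsilon_\theta(w)=W_t$ and $g\le\ell$, the lemma yields $\Delta_t\le CW_t+4\Delta_k$. Since $W_k\le W_t/8$, the first claim follows by induction on $t$.

For the second claim, write $W=W_t$. Lemma \ref{lem:exp} gives $\E(L_W(0,x)-g(x))_+\le W$, and the first claim gives $g(x)-f_W(x)\le CW$. Hence $\E|L_W(0,x)-g(x)|\le CW$. Finally, $L(0,x)-L_W(0,x)$ is non-negative, with mean at most $g(x)-f_W(x)$.
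\end{proof}

\section{Fluctuations: proof of Theorem \ref{thm:fluct}}\label{sec:fluct}

Throughout this section $\theta$ is regular and $t$ is large. We write $W=W_t$, $H=H_t$ and $\ell=\ell_W$.

\subsection{Lower bounds}

All the lower bounds come from a single site of high weight within distance $H$ of the line in direction $\theta$.

\begin{prop}\label{prop:plant}
Let $x=(t,y)$ with $|y-\theta t|\le3$. Then:
\begin{enumerate}[(i)]
\item $f_W(x)\le g(x)-cW$;
\item $\Pb(L(0,x)\ge g(x)+RW)\ge cR^{-\alpha}$ for all $R\ge1$;
\item $\Pb(D_t\ge H/20)\ge c$.
\end{enumerate}
\end{prop}
\begin{proof}
For $K\ge1$ let $F=\{v:\omega_v>KW\}$. Define $\omega'$ by replacing each weight in $F$ with an independent sample from the law of $\omega_0$ conditioned on $\{\omega_0\le KW\}$. Then $\omega'$ is independent of $F$, and $\tau_W(\omega)\le\omega'\le\omega$. Write $L'$ for its passage times, and let
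\[
\Lambda=\{(s,z)\in\Z^2:t/3\le s\le2t/3,\ H/20\le z-\theta s\le H/10\}.
\]
By \eqref{eqn:balance}, $\#\Lambda\asymp W^\alpha$, so the event $E=\{F\cap\Lambda\ne\emptyset\}$ has probability at least $cK^{-\alpha}$.

For $v\in\Lambda$, set $T_v=L'(0,v)-\omega'_v+L'(v,x)$. Since $H_s\ge H/3$ for $s\ge t/3$, Proposition \ref{prop:mean} and \eqref{eqn:cheap} apply to both $v$ and $x-v$. They give
\[
\E T_v\ge f_W(v)+f_W(x-v)-\E\omega_0\ge\ell(x)-CW\ge g(x)-CW.
\]
Also $T_v\le L'(0,x)\le L(0,x)$. By \eqref{eqn:L1} and $f\le g$, there is thus $C_1\ge1$, independent of $K$, with
\begin{equation}\label{eqn:Tv}
\E|T_v-g(x)|\le C_1W,\qquad \E[L'(0,x)-T_v]\le C_1W.
\end{equation}
On $E$, let $V$ be the first site of $F\cap\Lambda$ in a fixed order. Then $L(0,x)\ge T_V+KW$. Since $\omega'$ is independent of $F$, the bounds \eqref{eqn:Tv} hold for $T_V$ conditionally on $F$.

(i) Take $K=2C_1$. Then $\E[L(0,x)-L'(0,x)]\ge\Pb(E)\,C_1W\ge cW$. So $f_W(x)\le\E L'(0,x)\le g(x)-cW$.

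(ii) Take $K=R+2C_1$. Given $E$, Markov's inequality shows that $T_V\ge g(x)-2C_1W$ with probability at least $1/2$.

(iii) Let $x=x_t$, and let $\Gamma$ be the set of sites $(s,z)$ with $1\le s\le t$ and $|z-\theta s|<H/20$. It is disjoint from $\Lambda$ and has at most $CW^\alpha$ sites. Fix $K\ge2C_1$ so large that $\Pb(F\cap\Gamma=\emptyset)\ge1/2$. With probability at least $\Pb(E)/4$, the event $E$ occurs, $F\cap\Gamma=\emptyset$, and $L'(0,x)-T_V<KW$. Every path from $0$ to $x$ within $\Gamma$ then has weight at most $L'(0,x)<T_V+KW\le L(0,x)$, so it is not a geodesic.
\end{proof}

We can now complete \eqref{eqn:gain}.

\begin{prop}\label{prop:lower}
For all large $w$, we have $G_w(\theta)\ge c\,\epsilon_\theta(w)$.
\end{prop}
\begin{proof}
Let $k$ be the least integer with $W_k\ge2w$, so that $W_k\le4w$. Let $t=Qk$, where the integer $Q\ge100$ is chosen below. We apply Lemma \ref{lem:coarse} with truncation level $W_k$ and $\theta'=\theta$.

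The point $m\theta+2y_k$ is within $2$ of $\theta t$. For integers $y$ with $|y-\theta t|\le3$, we have $(\ell-g)(t,y)\ge W_t-C$ by \eqref{eqn:lip} and the bound on the slope of $\ell$. Proposition \ref{prop:plant}(i) and $f_{W_k}\le f_{W_t}$ then give $h(m\theta+2y_k)\ge(1+c_1)W_t-C$, with $c_1>0$ independent of $Q$. Since $\Delta_k\le CW_k$ and $W_k\le Q^{-1/3}W_t$, the lemma yields
\[
(1-Q^{-1/3})\big((1+c_1)W_t-C\big)\le W_t+tG_{W_k/2}(\theta)+CQ^{-1/3}(\log Q)W_t .
\]
For a large enough constant $Q$ and all large $w$, this forces $tG_{W_k/2}(\theta)\ge c_1W_t/2$. Hence
\[
G_w(\theta)\ge G_{W_k/2}(\theta)\ge\frac{c_1W_k}{2Qk}=\frac{c_1}{2Q}\,\epsilon(W_k)\ge c\,\epsilon(w),
\]
where the last step uses Lemma \ref{lem:scales}(i).
\end{proof}

\subsection{Localisation of the geodesic}

\begin{prop}\label{prop:trans}
For all $R\ge1$, we have $\Pb(D_t\ge RH)\le C/R$.
\end{prop}
\begin{proof}
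Define
\[
\ell^\pm(s,y)=\ell(s,y)\mp\frac{W}{2H}(y-\theta s),\qquad
P_s^\pm=\max_{0\le y\le s}\{L(0,(s,y))-\ell^\pm(s,y)\}.
\]
By \eqref{eqn:cost}, $\ell^\pm\ge g$. Continuing from the maximiser at time $s$ shows that $P^\pm_{s+s'}$ is at least $P^\pm_s$ plus a copy of $P^\pm_{s'}$, which is independent of the weights $\mathcal F_s$ up to time $s$. The law of large numbers and Proposition \ref{prop:martin}(i) therefore give $\E P_s^\pm\le0$.

For $s\le t$ we have $P_s^\pm\ge L(0,x_s)-\ell^\pm(x_s)$ and $|\ell^\pm(x_s)-g(x_s)|\le W+C$. So the negative part of $P_s^\pm$ has mean at most $CW$ by \eqref{eqn:L1}, and hence $\E|P_s^\pm|\le CW$. It follows that $P_s^\pm\le\E[|P_t^\pm|\mid\mathcal F_s]+CW$, and Doob's inequality gives
\begin{equation}\label{eqn:doob}
\Pb\Big(\max_{s\le t}P^\pm_s\ge RW\Big)\le C/R .
\end{equation}
Let $\check P_s^\pm$ be defined in the same way from the reflected weights $(\omega_{x_t-v})_v$. These also satisfy \eqref{eqn:doob}.

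Now suppose that $v=(s,y)$ lies on a geodesic from $0$ to $x_t$. Then
\[
L(0,x_t)\le P_s^\pm+\check P^\mp_{t-s}+\omega_{x_t}+\ell^\pm(v)+\ell^\mp(x_t-v).
\]
Since $W/H\le C$, we have $\ell^\pm(v)+\ell^\mp(x_t-v)\le\ell(x_t)\mp\frac WH(y-\theta s)+C$. Therefore
\[
\pm\frac WH(y-\theta s)\le\max_{s'\le t}P_{s'}^\pm+\max_{s'\le t}\check P^\mp_{s'}+\omega_{x_t}+\ell(x_t)-L(0,x_t)+C .
\]
By \eqref{eqn:doob} and \eqref{eqn:L1}, the right side exceeds $RW/2$ with probability at most $C/R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fluct} and \ref{thm:exponents}(i)]
Propositions \ref{prop:mean}, \ref{prop:plant} and \ref{prop:trans} prove \eqref{eqn:main1} and \eqref{eqn:main2} in every regular direction. Now apply Lemma \ref{lem:regular}(i) and (ii).
\end{proof}

\section{Regularity of the shape: proof of Theorems \ref{thm:shape} and \ref{thm:exponents}}\label{sec:reg}

\subsection{Strict concavity}

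\begin{proof}[Proof of Theorem \ref{thm:shape}(i)]
Suppose that $[\theta_0,\theta_1]$ is a maximal non-trivial interval on which $g$ is affine, and let $\theta$ be its midpoint. By Lemma \ref{lem:regular}(iii) and Proposition \ref{prop:lower}, $G_w(\theta)\ge cw^{1-\alpha/2}$ for large $w$.

If $\theta_i\in(0,1)$, maximality gives $d_{\theta_i}(r)>0$ for all $r>0$, so $\delta_{\theta_i}(w)\to0$ as $w\to\infty$. Since $\gamma>\alpha/2-1$, Proposition \ref{prop:upper} gives
\[
G_w(\theta_i)\le Cw^{1-\alpha/2}\sup_{0<s\le1}s^{\gamma+1-\alpha/2}\sqrt{\delta_{\theta_i}(sw)}=o(w^{1-\alpha/2}).
\]
If $\theta_i\in\{0,1\}$, there is only one path in direction $\theta_i$. Then $G_w(\theta_i)\le\E[\omega_0^2]/w$ by \eqref{eqn:loss}, which is again $o(w^{1-\alpha/2})$.

But $G_w=g-g_w$ is convex on $[\theta_0,\theta_1]$, so $G_w(\theta)\le\max\{G_w(\theta_0),G_w(\theta_1)\}$. This is a contradiction.
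\end{proof}

\subsection{The doubling property}

\begin{prop}\label{prop:doubling}
Let $\alpha<3$, and let $J\subset(0,1)$ be a compact interval. There are $M<\infty$ and $r_0>0$ such that
\[
\kappa([\theta-2r,\theta+2r])\le M\kappa((\theta-r,\theta+r))\qquad\text{for all }\theta\in J,\ 0<r\le r_0 .
\]
\end{prop}
\begin{proof}
Let $J'\subset(0,1)$ be a compact interval containing $J$ in its interior. By Lemma \ref{lem:regular}(i) and Propositions \ref{prop:upper} and \ref{prop:lower}, there are $c_1,C_1,w_0$ such that
\begin{equation}\label{eqn:twosided}
c_1\le\frac{G_w(\theta')}{\sqrt{w^{2-\alpha}\delta_{\theta'}(w)}}\le C_1\qquad\text{for }\theta'\in J',\ w\ge w_0.
\end{equation}
Let $N\ge4$ be an integer, to be chosen in terms of $c_1$ and $C_1$. Put $B=4N^2$, $I=N^2+1$ and $M=2B^I+1$. Take $r_0$ so small that the $(2N+3)r_0$-neighbourhood of $J$ lies in $J'$, and that $N^2r_0\kappa(J')^2\le w_0^{2-\alpha}$.

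Suppose that the claim fails at $(\theta,r)$, and write $m_*=\kappa((\theta-r,\theta+r))$. The argument is the same on both sides of $\theta$, so we may assume that $\Theta:=\kappa([\theta-2r,\theta))>B^Im_*$.

\textbf{Step 1: an interval on which $g$ is almost affine.} For $1\le i\le I$, let $m_i=\Theta B^{-i}\in(m_*,\Theta)$ and
\[
a_i=\sup\{a:\kappa((\theta-a,\theta))\le m_i\}\in[r,2r],\qquad
b_i=\sup\{b\le Nr:\kappa((\theta,\theta+b))\le m_i\}\in[r,Nr].
\]
Both sequences are non-increasing, and their total decrease is at most $Nr$. So for some $i<I$,
\[
(a_i-a_{i+1})+(b_i-b_{i+1})\le r/N.
\]
Set $\theta_0=\theta-a_{i+1}$, $\theta_1=\theta+b_{i+1}$ and $\zeta=Nrm_{i+1}$. Write $\theta=(1-\beta)\theta_0+\beta\theta_1$. Since $\kappa((\theta_0,\theta_1))\le3m_{i+1}$,
\begin{equation}\label{eqn:chord}
g(\theta)-(1-\beta)g(\theta_0)-\beta g(\theta_1)\le(\theta-\theta_0)\,\kappa((\theta_0,\theta_1))\le6\zeta/N .
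\end{equation}
On the other hand, $\kappa([\theta-a_i,\theta))\ge m_i$, so
\begin{equation}\label{eqn:wall}
\kappa([\theta-a_i,\theta_0])\ge m_i-m_{i+1}\ge2N\zeta/r .
\end{equation}
If $b_i<Nr$, the same bound holds for $\kappa([\theta_1,\theta+b_i])$. Each of these two intervals has length at most $r/N$.

\textbf{Step 2: comparing the values of $G_w$.} Define $w$ by $w^{2-\alpha}=\zeta^2/r$. Then $w\ge w_0$, by the choice of $r_0$. By \eqref{eqn:delta} and \eqref{eqn:twosided}, for $\theta'\in J'$ and $0<qr\le\theta'\wedge(1-\theta')$,
\[
d_{\theta'}(qr)\le\sqrt q\,\zeta\ \Longrightarrow\ G_w(\theta')\ge c_1\sqrt q\,\zeta,\qquad
d_{\theta'}(qr)>\sqrt q\,\zeta\ \Longrightarrow\ G_w(\theta')\le C_1\sqrt q\,\zeta .
\]
We apply this at three points.
\begin{itemize}
\item Since $d_\theta(r)\le rm_*\le\zeta$, we have $G_w(\theta)\ge c_1\zeta$.
\item By \eqref{eqn:wall}, $d_{\theta_0}(2r/N)\ge2\zeta$. So $G_w(\theta_0)\le C_1\zeta\sqrt{2/N}$.
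\item If $b_i<Nr$, then in the same way $G_w(\theta_1)\le C_1\zeta\sqrt{2/N}$. Otherwise $b_{i+1}\ge(N-1)r$, so $\beta\le2/N$. The interval in \eqref{eqn:wall} lies within distance $(N+2)r$ of $\theta_1$, so $d_{\theta_1}((N+3)r)\ge2N\zeta$. Hence $G_w(\theta_1)\le C_1\zeta\sqrt{N+3}$.
\end{itemize}
In either case, $(1-\beta)G_w(\theta_0)+\beta G_w(\theta_1)\le5C_1\zeta/\sqrt N$. By \eqref{eqn:chord} and the concavity of $g_w$,
\[
c_1\zeta\le G_w(\theta)\le(1-\beta)G_w(\theta_0)+\beta G_w(\theta_1)+\frac{6\zeta}N\le\Big(\frac{5C_1}{\sqrt N}+\frac6N\Big)\zeta .
\]
Since $\zeta>0$, this is false when $N$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}(ii)]
It remains to show that $\kappa$ has no atoms. For $\theta\in(0,1)$ and large $j$, Proposition \ref{prop:doubling} gives
\[
\kappa\big((\theta+3^{-j},\theta+3^{1-j})\big)\ge\kappa(\{\theta\})/M.
\]
These intervals are disjoint and $\kappa$ is locally finite, so $\kappa(\{\theta\})=0$.
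\end{proof}

\subsection{Quadratic directions}

\begin{proof}[Proof of Theorem \ref{thm:exponents}(ii)]
Let $J\subset(0,1)$ be a compact interval, take $M$ and $r_0$ from Proposition \ref{prop:doubling}, and let $I_0\subset J$ be any non-trivial closed interval of length at most $r_0$. We find a quadratic direction in $I_0$.

For an interval $I\subset I_0$, write $\rho(I)=\kappa(I)/|I|$. This is positive by Theorem \ref{thm:shape}(i). Since $\kappa$ has no atoms, the values of $\rho$ on the two halves of $I$ have average $\rho(I)$. By two applications of Proposition \ref{prop:doubling}, each of them lies in $[2M^{-2}\rho(I),2\rho(I)]$.

Given $I_j$, let $I_{j+1}$ be a closed half of $I_j$. We choose the half with the larger value of $\rho$ if $\rho(I_j)\le\rho(I_0)$, and the half with the smaller value otherwise. By induction,
\[
2M^{-2}\rho(I_0)\le\rho(I_j)\le2\rho(I_0)\qquad\text{for all }j.
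\]
Let $\theta$ be the common point of the $I_j$. The interval $[\theta-|I_j|,\theta+|I_j|]$ contains $I_j$ and, by doubling, has $\kappa$-measure at most $M^2\kappa(I_j)$. Hence $\kappa([\theta-r,\theta+r])\asymp r$ as $r\downarrow0$. Since
\[
\tfrac r2\,\kappa([\theta-r/2,\theta+r/2])\le d_\theta(r)\le r\,\kappa([\theta-r,\theta+r]),
\]
the direction $\theta$ is quadratic.

Finally, for Lebesgue-almost every $\theta$ we have $\kappa([\theta-r,\theta+r])=O(r)$, and so $d_\theta(r)=O(r^2)$. Then $\epsilon_\theta(w)\ge cw^{-(2\alpha-4)/3}$ for $w\ge1$. This gives $W_t\ge ct^\chi$, and \eqref{eqn:balance} gives $H_t\ge ct^\xi$.
\end{proof}

\begin{thebibliography}{GLBR15}

\bibitem[Ale97]{Alex} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.}, 25:30--55, 1997.

\bibitem[AP22]{AP} E.~Archer and A.~Pein. Parabolic Anderson model on critical Galton-Watson trees in a Pareto environment. arXiv preprint, 2022.

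\bibitem[AD13]{AD} A.~Auffinger and M.~Damron. Differentiability at the edge of the percolation cone and related results in first-passage percolation. \emph{Probab. Theory Related Fields}, 156, 2013.

\bibitem[ADH17]{ADH} A.~Auffinger, M.~Damron, and J.~Hanson. \emph{50 years of first-passage percolation}. American Mathematical Society, 2017.

\bibitem[AL11]{AL} A.~Auffinger and O.~Louidor. Directed polymers in a random environment with heavy tails. \emph{Comm. Pure Appl. Math.}, 64, 2011.

\bibitem[BD23]{BD} Y.~Bakhtin and D.~Dow. Differentiability of the shape function for directed polymers in continuous space. arXiv preprint, 2023.

\bibitem[BSS14]{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv preprint, 2014.

\bibitem[BT19]{BT} Q.~Berger and N.~Torri. Directed polymers in heavy-tail random environment. \emph{Ann. Probab.}, 47, 2019.

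\bibitem[BBP07]{BBP} G.~Biroli, J.-P. Bouchaud, and M.~Potters. Extreme value problems in random matrix theory and other disordered systems. \emph{J. Stat. Mech.}, P07019, 2007.

\bibitem[Cat12]{Catoni} O.~Catoni. Challenging the empirical mean and empirical variance: a deviation study. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 48, 2012.

\bibitem[DH13]{DH} M.~Damron and M.~Hochman. Examples of nonpolygonal limit shapes in i.i.d.\ first-passage percolation and infinite coexistence in spatial growth models. \emph{Ann. Appl. Probab.}, 23, 2013.

\bibitem[DZ16]{DZ} P.~S. Dey and N.~Zygouras. High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder. \emph{Ann. Probab.}, 44, 2016.

\bibitem[DL81]{DL} R.~Durrett and T.~M. Liggett. The shape of the limit set in Richardson's growth model. \emph{Ann. Probab.}, 9, 1981.

\bibitem[GGN24]{GGN} S.~Ganguly, V.~Ginsburg, and K.~Nam. Last passage percolation in hierarchical environments. arXiv preprint, 2024.

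\bibitem[GRS17]{GRS} N.~Georgiou, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Geodesics and the competition interface for the corner growth model. \emph{Probab. Theory Related Fields}, 169, 2017.

\bibitem[GLBR15]{GLBR} T.~Gueudr\'e, P.~Le~Doussal, J.-P. Bouchaud, and A.~Rosso. Ground-state statistics of directed polymers with heavy-tailed disorder. \emph{Phys. Rev. E}, 91, 2015.

\bibitem[HM07]{HM} B.~Hambly and J.~B. Martin. Heavy tails in last-passage percolation. \emph{Probab. Theory Related Fields}, 137:227--275, 2007.

\bibitem[Joh00]{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.}, 209:437--476, 2000.

\bibitem[KLMS09]{KLMS} W.~K\"onig, H.~Lacoin, P.~M\"orters, and N.~Sidorova. A two cities theorem for the parabolic Anderson model. \emph{Ann. Probab.}, 37:347--392, 2009.

\bibitem[Kru91]{Krug} J.~Krug. Kinetic roughening by exceptional fluctuations. \emph{J. Physique I}, 1, 1991.

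\bibitem[Mar04]{Martin} J.~B. Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.}, 32:2908--2937, 2004.

\bibitem[Mau91]{Maurey} B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.}, 1:188--197, 1991.

\bibitem[NP95]{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.}, 23:977--1005, 1995.

\bibitem[Ros81]{Rost} H.~Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete}, 58:41--53, 1981.

\bibitem[Tal95]{Tal} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES}, 81:73--205, 1995.

\bibitem[Zha90]{Zhang} Y.-C. Zhang. Growth anomaly and its implications. \emph{Physica A}, 170:1--13, 1990.

\end{thebibliography}

\end{document}
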